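\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Dehn--Seidel twists and the $C^0$ symplectic mapping class group of Liouville and Weinstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Gex}{G_{\mathrm{ex}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}{Question}
\newtheorem{thmi}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
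\newtheorem{rk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
In any Liouville domain of dimension at least four, we show that no non-empty product of right-handed Dehn--Seidel twists lies in the identity component of the group of symplectic homeomorphisms relative to the boundary. For Weinstein domains we prove that this group is locally contractible, so that the $C^0$ symplectic mapping class group is a quotient of the smooth one. For every Weinstein domain of dimension four, the two mapping class groups are isomorphic.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Throughout, $(M^{2n},\omega=d\lambda)$ is a connected Liouville domain with $n\geq2$. We write $G=\Symp_c(M,\omega)$ for the group of symplectomorphisms supported in the interior of $M$, and $G_0$ for the subgroup of those which are smoothly isotopic to the identity in $G$.

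\subsubsection*{Symplectic homeomorphisms}

By the rigidity theorem of Eliashberg and Gromov, a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic. This motivates the study of the closure $\Gb$ of $G$ in the homeomorphism group of $M$. We measure the size of $\varphi\in\Gb$ by
\[
\|\varphi\|=\max_{z\in M}d(\varphi(z),z),
\]
where $d$ is a Riemannian distance. The group $\pi_0(\Gb)$ of path components is the \emph{$C^0$ symplectic mapping class group}. It receives a homomorphism from the smooth one,
\[
J:\pi_0(G)=G/G_0\longrightarrow\pi_0(\Gb).
\]
Jannaud, who began the study of $J$ in \cite{Ja21}, raises the following two questions there for general symplectic manifolds.

\begin{question}\label{q:local}
Is the group of symplectic homeomorphisms locally path-connected? Is the $C^0$-closure of the Hamiltonian group?
\end{question}

\begin{question}\label{q:J}
Is $J$ injective? Is it surjective?
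\end{question}

Injectivity is tied to an older problem: is the identity component of the symplectomorphism group $C^0$-closed in the whole group \cite{LMP98}? Both questions have positive answers for surfaces. Local path-connectedness is also known for the standard ball, by the Alexander trick; see \cite{Fa80,Sey13}. To our knowledge these were the only known cases of Question~\ref{q:local}. The strongest result on injectivity is due to Atallah, Mak and Wu \cite{AMW25}. They prove that the Hamiltonian group is a $C^0$-connected component of the symplectomorphism group for positive rational surfaces of type $\mathbb D$, and they explain how to obtain the same for $A_k$ Milnor fibres. Their proofs rely on a prior computation of the smooth mapping class group, and they ask for examples where none is needed.

\subsubsection*{Dehn--Seidel twists}

A parametrized Lagrangian sphere $L$ in the interior of $M$ determines a right-handed Dehn--Seidel twist $\tau_L\in G$. Seidel \cite{Se00} showed that $\tau_L$ has infinite order in $\pi_0(G)$ in many cases where it has finite order smoothly. Barth, Geiges and Zehmisch \cite[Theorem 1.4]{BGZ19} later proved that a non-empty product of right-handed twists never belongs to $G_0$. The first $C^0$ result of this kind is the following.

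\begin{thmi}[Jannaud \cite{Ja21}]\label{thm:Jannaud}
Assume that $n$ is even, that $2c_1(M)=0$, and that $L$ meets a second Lagrangian sphere transversally in exactly one point. Then for $k\neq0$ the map $\tau_L^{2k}$ is not in the identity component of the group of symplectic homeomorphisms.
\end{thmi}

In \cite{Ja22} Jannaud treats pairs of non-isomorphic spheres whose Floer cohomology has rank at least two, and extends Keating's free subgroups \cite{Ke14} to the $C^0$ setting. Both papers detect a twist through its action on a second closed Lagrangian. Our first theorem needs no second Lagrangian and no condition on $n$ or $c_1$.

\begin{thmx}\label{thm:A}
Let $M$ be a Liouville domain of dimension at least four, and let $L_1,\dots,L_m$, $m\geq1$, be Lagrangian spheres in $M$, not necessarily distinct. Then $\tau_{L_1}\cdots\tau_{L_m}$ is not in the connected component of the identity in $\Gb$.

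In particular, every Dehn--Seidel twist has infinite order in $\pi_0(\Gb)$, and none of its non-zero powers is a uniform limit of elements of $G_0$.
\end{thmx}

The proof of Theorem~\ref{thm:Jannaud} allows maps which move $\partial M$. A statement without hypotheses cannot allow this, since $\tau^2$ becomes Hamiltonian on the disc cotangent bundle of $S^n$ once the boundary may move.

\subsubsection*{The $C^0$ symplectic mapping class group of a Weinstein domain}

For Weinstein domains we obtain information on the whole group. The next theorem answers Question~\ref{q:local} and the second half of Question~\ref{q:J} for these domains, in every dimension.

\begin{thmx}\label{thm:B}
Let $M$ be a Weinstein domain. There are $\varepsilon,C>0$ and a continuous map
\[
h:\{\varphi\in\Gb:\|\varphi\|<\varepsilon\}\times[0,1]\longrightarrow\Gb
\]
with $h(\varphi,0)=\varphi$, $h(\varphi,1)=\Id$ and $\|h(\varphi,t)\|\leq C\|\varphi\|$. If $\varphi\in G$ and $t<1$, then $h(\varphi,t)\in\varphi G_0$.

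In particular $\Gb$ is locally contractible, its connected components are path-connected, and $J$ is surjective.
\end{thmx}

The homotopy $h$ preserves $G$, $G_0$ and the closure $\overline{G_0}$, so these groups are also locally contractible in the $C^0$-topology. Here $G_0$ is the compactly supported Hamiltonian group, because $H^1(M,\partial M;\R)=0$. In dimension four we answer Question~\ref{q:J} completely.

\begin{thmx}\label{thm:C}
Let $M$ be a Weinstein domain of dimension four. Then $G_0$ is open and closed in $G$ for the $C^0$-topology, and $J:\pi_0(G)\to\pi_0(\Gb)$ is an isomorphism.
\end{thmx}

No knowledge of $\pi_0(G)$ enters the proof, and every statement about this group becomes a statement about $\pi_0(\Gb)$. For instance, $\pi_0(\Gb)$ is infinite cyclic for the disc cotangent bundle of $S^2$ \cite{Se98}, and it is the braid group on $k+1$ strands for the four-dimensional $A_k$ Milnor fibre \cite{Ev11,Wu14}. Any splitting of a monodromy homomorphism also carries over; compare \cite[Question 8.4]{KSW26}.

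We do not treat closed manifolds, and we do not prove that $J$ is injective in dimension six or more. For the ball, injectivity would mean that $\Symp_c(\R^{2n})$ is connected; see Remark~\ref{rk:kernel}.

\subsection*{Techniques involved}

\subsubsection*{Squeezing}

For Theorem~\ref{thm:B} we construct a fixed product $S(\varphi)$ of conjugates of $\varphi^{\pm1}$, canonically isotopic to $\varphi$, with $\|S(\varphi)\|\leq\frac12\|\varphi\|$ for small $\varphi$. Conjugation by the backward Liouville flow shrinks displacements across the core of a handle, but stretches those along it. We compensate by filling the core with many compressed copies of $\varphi$. This step is modelled on the push-pull and wrapping arguments which go back to the work of \v Cernavski\u\i\ \cite{Ce69} and Edwards--Kirby \cite{EK71} on homeomorphism groups.

\subsubsection*{Cocores}

For Theorem~\ref{thm:C} we put the cocores of the critical handles back in place, using the unknotting theorem of Eliashberg and Polterovich \cite{EP96}. Their complement is subcritical, and Gromov's holomorphic foliations \cite{Gr85} apply to it.

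\subsubsection*{Floer theory of graphs}

For Theorem~\ref{thm:A} we borrow from \cite{Ja21} the idea of applying the theorem of Abouzaid and Kragh to a Lagrangian which has been moved only slightly. We apply it to the diagonal of $M\times M$, completed to a closed Lagrangian, and we conclude with the exact triangle for the graph of a twist \cite{WW16,MW18}. A counterexample to the nearby Lagrangian conjecture has recently been announced \cite{OAI26}. It does not affect the Floer-theoretic statement that we use.

\subsection*{Organisation}

Section~\ref{sec:prelim} fixes notation and introduces words in conjugates. Theorem~\ref{thm:B} is proved in Section~\ref{sec:squeeze}, Theorem~\ref{thm:C} in Section~\ref{sec:four}, and Theorem~\ref{thm:A} in Section~\ref{sec:twist}. The last section depends only on the first.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be the completion of $M$, let $Z$ be its Liouville vector field and $Z^t$ the flow of $Z$. Elements of $\Gb$ are extended to $X$ by the identity, and $d$ is the distance of a Riemannian metric on $X$. Changing the metric changes $\|\cdot\|$ by a bounded factor. Note that $\|\varphi^{-1}\|=\|\varphi\|$ and that $\Gb$ is a topological group. For a diffeomorphism $c$ of $X$ which multiplies $\omega$ by a positive constant, we put
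\[
\varphi^c=c\circ\varphi\circ c^{-1}.
\]
If $c(M)\subset M$, this operation preserves $G$ and $\Gb$, and $\|\varphi^c\|$ is at most a constant times $\|\varphi\|$.

The domain is \emph{Weinstein} if $Z$ is gradient-like for a Morse function $f$ having $\partial M$ as a regular level. Our reference for these structures is \cite{CE12}.

\begin{rk}\label{rk:domain}
Homotopic Weinstein domains have symplectomorphic completions \cite[Proposition 11.8]{CE12}. So for any Weinstein structure homotopic to the given one, we may regard $M$ as a subset of a large sublevel set $M'\subset X$ of the new structure. Moreover every compact subset of $X$ is sent into the interior of $M$ by $Z^{-t}$ for large $t$, where $Z$ is the original field. In particular, an element of $G$ which is isotopic to the identity in $\Symp_c(X)$ belongs to $G_0$.
\end{rk}

\begin{lemma}\label{lem:open}
Let $H\subset G'\subset G$ be subgroups, and suppose that $H$ contains every $\varphi\in G'$ with $\|\varphi\|<\varepsilon$. Then $\overline H$ is open and closed in $\overline{G'}$, we have $\overline H\cap G'=H$, and every coset of $\overline H$ in $\overline{G'}$ meets $G'$.
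\end{lemma}

\begin{proof}
The subgroup $\overline H$ contains the open $\varepsilon$-ball of $\overline{G'}$. Hence its cosets are open, and they meet the dense subgroup $G'$. If $\varphi\in\overline H\cap G'$, there is $\psi\in H$ with $\|\varphi\psi^{-1}\|<\varepsilon$, so $\varphi\in H$.
\end{proof}

Call a diffeomorphism of $X$ \emph{admissible} if it is a composition of maps $Z^{-t}$ with $t\geq0$ and of Hamiltonian diffeomorphisms generated by Hamiltonians supported in the interior of $M$. Admissible maps send $M$ into itself.

\begin{dfn}
A \emph{word} $W$ is a finite sequence of \emph{letters} $(c_1,e_1),\dots,(c_r,e_r)$, where the \emph{conjugators} $c_j$ are admissible and $e_j=\pm1$. Its \emph{degree} is $\sum e_j$. It acts on $\Gb$ by
\[
W(\varphi)=(\varphi^{c_1})^{e_1}\circ\dots\circ(\varphi^{c_r})^{e_r}.
\]
\end{dfn}

The composition $\varphi\mapsto W(W'(\varphi))$ is again given by a word, denoted $W\circ W'$, and degrees multiply.

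\begin{lemma}\label{lem:word}
Let $W$ be a word of degree one. There are $C>0$ and words $W_t$, $t\in[0,1]$, such that $(t,\varphi)\mapsto W_t(\varphi)$ is continuous on $[0,1]\times\Gb$, and
\[
W_0(\varphi)=\varphi,\qquad W_1(\varphi)=W(\varphi),\qquad\|W_t(\varphi)\|\leq C\|\varphi\|.
\]
For $\varphi\in G$, the path $W_t(\varphi)$ is a smooth isotopy in $G$.
\end{lemma}

\begin{proof}
Join each conjugator to the identity by a smooth path of admissible maps. These maps are uniformly Lipschitz on $M$, and at $t=0$ the word evaluates to $\varphi^{\sum e_j}=\varphi$.
\end{proof}

\section{Squeezing and local contractibility}\label{sec:squeeze}

\subsection{Result and idea of the proof}

\begin{thm}\label{thm:squeeze}
Every Weinstein domain is homotopic to one with the following property. For a suitable metric, there are a word $S$ of degree one and $\varepsilon>0$ such that
\[
\|S(\varphi)\|\leq\tfrac12\|\varphi\|\qquad\text{for all }\varphi\in\Gb\text{ with }\|\varphi\|<\varepsilon.
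\]
\end{thm}

The property persists when the domain is enlarged by its Liouville flow, as the proof will show.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose first that $M$ has the property of Theorem~\ref{thm:squeeze}, and let $S_t$ be given by Lemma~\ref{lem:word}. For $\|\varphi\|<\varepsilon$ and $t\in[j,j+1]$, $j\in\mathbb N$, set
\[
h(\varphi,t)=S_{t-j}\bigl(S^j(\varphi)\bigr).
\]
Then $\|h(\varphi,t)\|\leq C2^{-j}\|\varphi\|$, so $h$ extends continuously by $h(\varphi,\infty)=\Id$. Identifying $[0,\infty]$ with $[0,1]$ gives the required map.

In general, use Remark~\ref{rk:domain} to find $M'\supset M$ with this property, and let $h'$ be its contraction. Choose $t_0$ such that $Z^{-t_0}(M')$ lies in the interior of $M$, where $Z$ is the field of $M$. Follow first the path $\varphi^{Z^{-t}}$, $0\leq t\leq t_0$, and then the conjugate of $h'(\varphi,\cdot)$ by $Z^{-t_0}$.

The existence of $h$ shows that $\Gb$ is locally contractible and that its path components are open. They are therefore its connected components, and each of them meets the dense subgroup $G$.
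\end{proof}

The word $S$ will be a power of a word $R$, which conjugates by the backward Liouville flow and then duplicates near each critical point. We will see that $R$ halves displacements close to the critical points. Elsewhere it may increase them, but along any one trajectory this happens a bounded number of times.

\subsection{Local forms of a word}

\begin{dfn}
A word $V$ is a \emph{local form} of $W$ at $z\in X$ if there are a neighbourhood $U$ of $z$ and $\varepsilon>0$ such that $V(\varphi)=W(\varphi)$ on $U$ whenever $\|\varphi\|<\varepsilon$. If $c_1,\dots,c_r$ are the conjugators of $V$, its \emph{sources} at $z$ are the points $c_j^{-1}(z)$, and its \emph{weight} at $z$ is
\[
\sum_j\bigl\|dc_j\bigl(c_j^{-1}(z)\bigr)\bigr\|.
\]
\end{dfn}

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item A local form at $z$ remains one if we delete two adjacent letters $(c,e)$, $(c',-e)$ with $c^{-1}=c'^{-1}$ near $z$, or a letter whose source is not in $M$.
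\item Let $V$ be a local form of $W$ at $z$, and for each source $z_j$ of $V$ let $V_j$ be a local form of $W'$ at $z_j$. Substituting $V_j$ into the $j$-th letter of $V$ gives a local form of $W\circ W'$ at $z$. Its weight is at most the weight of $V$ at $z$ times the largest of the weights of the $V_j$ at $z_j$.
\item If $W$ has a local form of weight less than $\frac12$ at each point of $M$, then $\|W(\varphi)\|\leq\frac12\|\varphi\|$ for all sufficiently small $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each factor of a word moves points by $O(\|\varphi\|)$. So when we evaluate the word near $z$ and $\varphi$ is small, each factor $(\varphi^c)^{\pm1}$ is evaluated near $z$. Its value there depends only on $c^{-1}$ near $z$ and on $\varphi$ near $c^{-1}(z)$. This proves the first two points; the bound on the weight is the chain rule.

Given $\delta>0$, the factor $(\varphi^c)^{\pm1}$ moves points close enough to $z$ by at most $(\|dc(c^{-1}z)\|+\delta)\|\varphi\|$, provided $\varphi$ is small. Summing over the letters gives the estimate of the third point near $z$. We conclude by compactness of $M$.
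\end{proof}

\subsection{Duplication}

Fix $0\leq k\leq n$. On $\R^{2n}$ we use symplectic coordinates $(x,y,w)\in\R^k\times\R^k\times\R^{2n-2k}$, with $y$ dual to $x$, and we write $u=(y,w)$. Let $|x|$ be the supremum norm and $|u|$ the Euclidean norm. Put
\[
P=\{u=0\},\qquad Q=\{|x|<10,\ |u|<1\},\qquad\Gamma=P\cap\{|x|\leq6\}.
\]
The following construction takes place in $Q$. It defines a word as soon as a neighbourhood of $\overline Q$ is identified with an open subset of the interior of $M$, by a chart in which $\omega$ is a constant multiple of the standard form. The conjugators do not depend on this chart.

\begin{lemma}\label{lem:dup}
For every integer $N\geq1$ there is a word $D$ of degree one with the following properties.
\begin{enumerate}
\item Its conjugators are Hamiltonian diffeomorphisms compactly supported in $Q$ which preserve $P$.
\item At each $z\in\Gamma$, it has a local form made of at most $3^k$ of its letters. For each of their conjugators $c$, the restriction of $dc(c^{-1}z)$ to $P$ has norm at most $1/N$.
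\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$ take the single letter $(\Id,1)$. Assume $k\geq1$.

\emph{One variable.} For each integer $j$ with $|j|\leq7N$, choose a diffeomorphism $\beta_j$ of $\R$, supported in $(-9,9)$, such that
\[
\beta_j(s)=Ns-j\qquad\text{when }|Ns-j|\leq1.
\]
Let $\kappa$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. For $-7N\leq j<7N$ put $I_j=\{\frac13\leq Ns-j\leq\frac23\}$ and
\[
\gamma_j(s)=\kappa(Ns-j)\,\beta_j(s)+\bigl(1-\kappa(Ns-j)\bigr)\,\beta_{j+1}(s).
\]
To the left of $I_j$ we have $\gamma_j=\beta_{j+1}$, and to the right $\gamma_j=\beta_j$. On $I_j$ we have $\gamma_j(s)=Ns-j-1+\kappa(Ns-j)$, so that $\gamma_j'\geq N$ there. Thus $\gamma_j$ is also a diffeomorphism supported in $(-9,9)$. Consider the alternating sequence
\begin{equation}\label{eq:alt}
(\beta_{-7N},1),\ (\gamma_{-7N},-1),\ (\beta_{-7N+1},1),\ \dots,\ (\gamma_{7N-1},-1),\ (\beta_{7N},1).
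\end{equation}
Let $|s|\leq6$. If $I_l$ lies to the left of $s$, the adjacent terms $\beta_l,\gamma_l$ agree near $s$. If $I_l$ lies to the right of $s$, the adjacent terms $\gamma_l,\beta_{l+1}$ agree near $s$. Cancel all these pairs. What remains is $\beta_j,\gamma_j,\beta_{j+1}$ if $s\in I_j$, and $\beta_j$ alone if $|Ns-j|<\frac13$. Each remaining map has derivative at least $N$ at $s$ and sends $s$ into $[-1,1]$.

\emph{Lifting.} Let $\beta$ be one of the maps in \eqref{eq:alt}, and let $v_t$ be a vector field supported in $(-9,9)$ whose time-one map is $\beta$. Let $\chi$ be a cut-off function supported in $Q$ and equal to $1$ near $P\cap\{|x|\leq9\}$. For $1\leq i\leq k$, the Hamiltonian $\chi\,y_iv_t(x_i)$ generates (with the appropriate sign convention) a diffeomorphism $b_i(\beta)$ supported in $Q$. It preserves $P$ because of the factor $y_i$. Near $\Gamma$ it is the cotangent lift of $x_i\mapsto\beta(x_i)$, the other coordinates being unchanged.

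Let $D_i$ be the word obtained from \eqref{eq:alt} by replacing each $\beta$ with the conjugator $b_i(\beta)^{-1}$. It has degree one. The cotangent lift near a point depends only on the germ of $\beta$. Hence, by the first point of Lemma~\ref{lem:local}, the cancellations above give at each $z\in\Gamma$ a local form of $D_i$ with at most three letters. Its sources lie in $\Gamma$ again.

Set $D=D_1\circ\dots\circ D_k$. By substitution, $D$ has a local form at $z$ with at most $3^k$ letters. For each of them, the restriction of $c^{-1}$ to $P$ is, near $z$, a product of $k$ maps of one variable with derivatives at least $N$.
\end{proof}

\subsection{Choice of the Weinstein structure}

The order in which the constants are chosen matters. First take $N=16\cdot3^n$, and fix the word $D$ of Lemma~\ref{lem:dup} for each $k$. Let $\ell\geq1$ be a Lipschitz constant on $\R^{2n}$ for all their conjugators and the inverses of these. Then define $\mu$, $a$ and $T$ by
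\[
\mu=8\cdot3^n\ell,\qquad 2^{1/(2a)}=\mu,\qquad T=(\log2)/a.
\]
Note that $0<a<1$. Consider the Liouville field
\[
Z_a=-a\,x\,\partial_x+(1+a)\,y\,\partial_y+\tfrac12\,w\,\partial_w.
\]
Its time-$T$ map halves $x$ and multiplies $|u|$ by at least $\mu$.

After a homotopy, $M$ is obtained by attaching standard Weinstein handles one at a time \cite{We91,CE12}. So the critical points $p_1,\dots,p_m$ of $f$ have distinct values, and near each of them $Z=Z_1$ and $f$ is a diagonal quadratic function. We can replace $Z_1$ by $Z_a$ on a smaller neighbourhood. To do so, add to $Z$ the Hamiltonian vector field of $\pm(1-a)\chi\langle x,y\rangle$, where $\chi$ is a cut-off function with $|z|\,|d\chi(z)|\leq\delta$. The new field is $Z_{a(z)}+O(\delta|z|)$ with $a\leq a(z)\leq1$, and it is still gradient-like for $f$ if $\delta$ is small.

The field $Z_a$ is linear, so we may dilate the coordinates; this only multiplies the symplectic form by a constant. We can therefore make the copy $Q_i$ of $Q$ around $p_i$ as small as we like, and arrange that:
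\begin{itemize}
\item[(a)] the charts are disjoint, lie in the interior of $M$, and contain $Z^t(\overline{Q_i})$ for $0\leq t\leq T$;
\item[(b)] the intervals $f(\overline{Q_i})$ are pairwise disjoint;
\item[(c)] a flow line of $Z$ which leaves $Q_i$ never returns to $Q_i$.
\end{itemize}
To see (c), note that $|x|$ decreases and $|u|$ increases along the flow in the chart. So a flow line can only return after leaving the chart. On the way out, $f$ increases by a definite amount, which exceeds the oscillation of $f$ on $Q_i$ if $Q_i$ is small.

Finally we choose a metric which is Euclidean in the charts. Nothing in this set-up changes if $M$ is enlarged by its Liouville flow.

\subsection{Proof of Theorem~\ref{thm:squeeze}}

Let $D^{(i)}$ be the word $D$ in the chart at $p_i$, with $k$ the index of $p_i$. Define a word of degree one by
\[
R(\varphi)=D^{(1)}\circ\dots\circ D^{(m)}\bigl(\varphi^{Z^{-T}}\bigr).
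\]
Outside $Q_i$, all conjugators of $D^{(i)}$ are locally the identity, so $D^{(i)}$ has the local form $(\Id,1)$ there. Hence $R$ has the local form $(Z^{-T},1)$ at points outside all the $Q_i$. At a point of $Q_i$, it has a local form with conjugators $c\circ Z^{-T}$, where $c$ runs over the conjugators of $D^{(i)}$.

If $z$ belongs to the copy of $\Gamma$ in $Q_i$, we can use the shorter form of Lemma~\ref{lem:dup}. In the chart, $dZ^{-T}$ is multiplication by $2$ on $P$ and has norm at most $1/\mu$ on $P^\perp$. The weight at $z$ is thus at most
\[
3^n\Bigl(\frac2N+\frac\ell\mu\Bigr)=\frac14.
\]
A local form at $z$ is also one at nearby points, and its weight varies continuously. By compactness of $\Gamma$, there is $\eta\in(0,1)$ such that one of these shorter forms is valid, with weight at most $\frac12$, at each point of
\[
\bigcup_i\ \{z\in Q_i:\ |x|\leq6,\ |u|\leq\eta\}.
\]
Call these points \emph{good} and the other points of $M$ \emph{bad}.

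For each $z\in M$ fix a local form $V_z$ of $R$: a shorter form if $z$ is good, and the form described in the first paragraph if $z$ is bad. Delete the letters whose source is not in $M$. Only finitely many conjugators occur, so the weight of $V_z$ at $z$ is bounded by a constant $K\geq1$. A \emph{chain} is a sequence $z_0,z_1,\dots$ in $M$ such that $z_{l+1}$ is a source of $V_{z_l}$ at $z_l$.

\begin{lemma}\label{lem:chain}
There is an integer $b$ such that every chain has at most $b$ bad terms.
\end{lemma}

Assume this for the moment. By repeated use of the second point of Lemma~\ref{lem:local}, $R^j$ has at each $z_0\in M$ a local form whose weight is either zero or bounded by the product of the weights of $V_{z_0},\dots,V_{z_{j-1}}$ along some chain. This product is at most $K^b2^{-(j-b)}$. For large $j$ it is less than $\frac12$, and the third point of Lemma~\ref{lem:local} shows that $S=R^j$ proves the theorem. \qed

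\begin{proof}[Proof of Lemma~\ref{lem:chain}]
If $z_l$ lies in no $Q_i$, then $z_{l+1}=Z^T(z_l)$. If $z_l\in Q_i$, then $z_{l+1}=Z^T(c^{-1}z_l)$ with $c^{-1}z_l\in Q_i$.

When a chain leaves $Q_i$, it follows a flow line coming out of $Q_i$ until it next enters one of the boxes. By (c) this box is not $Q_i$, and by (b) it lies above $Q_i$ with respect to $f$. So the chain splits into at most $m$ runs of consecutive terms in a single box and at most $m+1$ runs outside the boxes.

On the compact set $M\setminus\bigcup Q_i$, the function $f\circ Z^T-f$ has a positive lower bound. Hence the runs outside the boxes have bounded length.

Consider a run in $Q_i$. Since $Z^T$ halves $x$, all its terms except the first satisfy $|x|<5$. The function $|u|$ is the distance to $P$, and each conjugator $c$ is $\ell$-Lipschitz and preserves $P$. So $|u(c^{-1}z)|\geq|u(z)|/\ell$, and each step multiplies $|u|$ by at least $\mu/\ell\geq2$. At most $1+\log_2(1/\eta)$ terms of the run can therefore satisfy $\eta<|u|<1$. The run has at most $2+\log_2(1/\eta)$ bad terms.
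\end{proof}

\begin{rk}\label{rk:kernel}
For a Weinstein domain, the kernel of $J$ consists of the classes which have representatives of arbitrarily small norm. Indeed, these classes form a subgroup, and they lie in the kernel by Theorem~\ref{thm:B}. By the same theorem, the preimage of this subgroup in $G$ contains all small elements, and Lemma~\ref{lem:open} gives the other inclusion. For the ball, every class has arbitrarily small representatives.
\end{rk}

\section{Dimension four}\label{sec:four}

\subsection{Result and structure of the proof}

\begin{thm}\label{thm:four}
Let $M$ be a Weinstein domain of dimension four. There is $\varepsilon>0$ such that every $\varphi\in G$ with $\|\varphi\|<\varepsilon$ belongs to $G_0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Lemma~\ref{lem:open} to $H=G_0$ and $G'=G$. The connected subgroup $\overline{G_0}$ is open and closed, so it is the identity component of $\Gb$. Moreover $\overline{G_0}\cap G=G_0$, and $G/G_0\to\Gb/\overline{G_0}$ is bijective. By Theorem~\ref{thm:B}, the last group is $\pi_0(\Gb)$.
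\end{proof}

We use the following standard description of $X$ \cite{CE12}. After a Weinstein homotopy, there is a single critical point of index $0$, there are $k$ of index $1$, and those of index $2$ lie on a common level above the others. The unstable manifolds $C_1,\dots,C_r$ of the index $2$ points are disjoint, properly embedded Lagrangian planes in $X$, called the \emph{cocores}. The complement $X\setminus\bigcup C_i$ consists of the points which flow backwards into the union of the handles of index $0$ and $1$, so it is the completion of this union.

Up to deformation there is only one way to attach $k$ Weinstein $1$-handles to the ball, since the space of attaching data (framed points in $S^3$) is connected. Consequently
\[
X\setminus\bigcup C_i\ \cong\ F\times\C,
\]
where $F$ is a sphere with $k+1$ punctures, each end having infinite area. By Remark~\ref{rk:domain}, Theorem~\ref{thm:four} follows from the next two propositions.

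\begin{prop}\label{prop:cocores}
There is $\varepsilon>0$ such that every $\varphi\in G$ with $\|\varphi\|<\varepsilon$ is isotopic in $\Symp_c(X)$ to a map which is the identity near $\bigcup C_i$.
\end{prop}

\begin{prop}\label{prop:subcritical}
Every element of $\Symp_c(F\times\C)$ is smoothly isotopic to the identity in this group.
\end{prop}

Proposition~\ref{prop:subcritical} is Gromov's theorem \cite{Gr85} for $k=0$, and is due to Evans \cite{Ev11} for $k=1$. The general case uses the same method, and we include a proof for completeness.

\subsection{Straightening the cocores}

We need two published results.
\begin{itemize}
\item Eliashberg--Polterovich \cite[Theorem 1.1.A]{EP96}: an embedded Lagrangian plane in $T^*\R^2$ which agrees with the zero section outside a compact set is carried to the zero section by a compactly supported Hamiltonian isotopy.
\item Smale \cite{Sm59}: the group of compactly supported diffeomorphisms of $\R^2$ is contractible.
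\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:cocores}]
Parametrize $C_i$ by $q\in\R^2$ so that $C_i\cap M\subset\{|q|<1\}$. Choose pairwise disjoint Weinstein neighbourhoods
\[
U_i\cong\{(q,p)\in T^*\R^2:\ |q|<3,\ |p|<\rho\}
\]
of the discs $\{|q|<3\}\subset C_i$, such that $U_i$ meets $\bigcup C_j$ only in its zero section. Choose $\varepsilon$ so that $\|\varphi\|<\varepsilon$ forces $\varphi$ to send the disc $\{|q|\leq1\}$ of $C_i$ into $U_i\cap\{|q|<2\}$, for every $i$. Write $m_s(q,p)=(q,sp)$.

\emph{Step 1: the cocores as sets.} Extend $\varphi(C_i)\cap U_i$ by the zero section to a Lagrangian plane $\Pi\subset T^*\R^2$. It agrees with the zero section outside a compact subset of $\{|q|<2\}$. Eliashberg and Polterovich provide a compactly supported isotopy $\Pi_t$ from $\Pi$ to the zero section, which may leave $U_i$.

Let $\Theta$ be the cotangent lift of a diffeomorphism $\R^2\to\{|q|<3\}$ which is the identity on $\{|q|\leq2\}$. Then $\Theta(\Pi)=\varphi(C_i)\cap U_i$. For small $s>0$, all the Lagrangians $m_s\Theta(\Pi_t)$ lie in $U_i$. Concatenate the path $m_\sigma\Theta(\Pi)$, with $\sigma$ going from $1$ to $s$, and the path $m_s\Theta(\Pi_t)$. This is a compactly supported Lagrangian isotopy in $U_i$ from $\varphi(C_i)\cap U_i$ to the zero section. As $H^1_c(\R^2;\R)=0$, it is induced by a Hamiltonian isotopy compactly supported in $U_i$. Doing this for every $i$, we isotope $\varphi$ to a map $\psi$ with $\psi(C_i)=C_i$.

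\emph{Step 2: pointwise.} By Smale's theorem, $\psi|_{C_i}$ is isotopic to the identity with compact support. Extend this isotopy by its cotangent lift, cut off near $C_i$. We may thus assume that $\psi$ fixes $C_i$ pointwise.

\emph{Step 3: near the cocores.} In a Weinstein neighbourhood of $C_i$, the germs $\psi_s=m_s^{-1}\psi\,m_s$ are symplectic for $s\in(0,1]$. The map $\psi$ is symplectic and fixes the zero section, so it induces the identity on the normal bundle. Hence the family extends smoothly to $s=0$, with $\psi_0=\Id$. The germs $\psi_s$ fix $C_i$ pointwise and are the identity for large $|q|$. They are therefore generated by a Hamiltonian which vanishes to second order along $C_i$ and vanishes for large $|q|$. Cutting it off gives a compactly supported Hamiltonian diffeomorphism $\theta_i$, supported close to $C_i$, which agrees with $\psi$ near $C_i$. The map $(\theta_1\cdots\theta_r)^{-1}\psi$ is as required.
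\end{proof}

\subsection{The subcritical case}

\begin{proof}[Proof of Proposition~\ref{prop:subcritical}]
Write $F=\CP^1\setminus\{a_0,\dots,a_k\}$ and $\C=\CP^1\setminus\{\infty\}$, with points $(a,b)\in F\times\C$. All ends have infinite area. By Moser's argument we may assume that $\omega=\sigma_1\oplus\sigma_2$, where each $\sigma_j$ equals $ds\wedge d\theta$ in a holomorphic coordinate $e^{-s-i\theta}$ centred at each puncture. Let $I_0$ be the product complex structure.

Let $\varphi$ be supported in the interior of $K_1\times K_2$, where $K_1$ and $K_2$ are the complements of small open discs around the punctures. Choose a path $I_t$ of $\omega$-compatible almost complex structures from $I_0$ to $I_1=\varphi_*I_0$, equal to $I_0$ outside $K_1\times K_2$.

\emph{Step 1: two foliations.} Extend $\sigma_1|_{K_1}$ and $\sigma_2|_{K_2}$ to area forms of equal total area on $\CP^1$. The $I_t$ extend to $\CP^1\times\CP^1$ and are compatible with the sum of these forms. By Gromov's theorem (\cite{Gr85}, \cite[Sections 9.4 and 9.5]{MS12}), the $I_t$-holomorphic spheres in the vertical class and in the horizontal class form two transverse fibrations, which depend smoothly on $t$. Each vertical leaf meets each horizontal leaf exactly once. The spheres $\{a\}\times\CP^1$ with $a\notin K_1$ and $\CP^1\times\{b\}$ with $b\notin K_2$ are leaves.

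Let the vertical leaf through $z$ meet $\CP^1\times\{\infty\}$ at $(p_t(z),\infty)$, and let the horizontal leaf through $z$ meet $\{a_0\}\times\CP^1$ at $(a_0,q_t(z))$. Then $f_t=(p_t,q_t)$ is a diffeomorphism which preserves $F\times\C$, and $f_0=\Id$, $f_1=\varphi^{-1}$. The fibres of $p_t$ are $I_t$-holomorphic, so $p_t^*\sigma_1(v,I_tv)\geq0$, with equality only if $v$ is tangent to a vertical leaf. The same holds for $q_t$ and the horizontal leaves. Hence $f_t^*\omega$ tames $I_t$ on $F\times\C$.

\emph{Step 2: compact support.} For $a$ near $a_i$, including $a=a_i$, we have
\[
f_t(a,b)=(a,g_{t,a}(b)),
\]
where $g_{t,a}$ is a smooth family of diffeomorphisms supported in $K_2$, equal to the identity for $t=0,1$. By Smale's theorem there is a smooth homotopy $g^r_{t,a}$, $r\in[0,1]$, from $g_{t,a}$ to the identity. It can be taken constant for $t=0,1$ and supported in a fixed disc $K_2'\supset K_2$.

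On the end at $a_i$, replace $g_{t,a}$ by $g'_{t,a}=g_{t,a}^{r(s)}$, where $r(s)$ increases from $0$ to $1$. Choose $r$ to start increasing at a large value of $s$ and to have small derivative. Where $r\neq0$, the derivative of $g'$ with respect to $a$, measured in the cylindrical metric, is then smaller than any prescribed $\delta$. The derivative with respect to $b$ is bounded, and its Jacobian is at least some $c>0$, independently of $\delta$. In this region $I_t=I_0$, and the new map $f_t'$ satisfies, for $v=(v_1,v_2)$,
\[
f_t'^*\omega(v,I_0v)\geq|v_1|^2+c|v_2|^2-C\delta\bigl(|v_1||v_2|+|v_1|^2\bigr).
\]
For small $\delta$, the form $f_t'^*\omega$ therefore still tames $I_t$.

For $b$ near $\infty$ we have $f_t(a,b)=(h_{t,b}(a),b)$, where $h_{t,b}$ is supported in $K_1$, $h_{t,\infty}=\Id$, and $h_{0,b}=h_{1,b}=\Id$. When $b$ is close to $\infty$, linear interpolation in the affine coordinate of $\CP^1\setminus\{a_0\}$ joins $h_{t,b}$ to the identity through diffeomorphisms supported in $K_1$. Use this homotopy in the same way, in a region where $b\notin K_2'$. This modification and the previous ones have disjoint supports.

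We obtain a compactly supported smooth isotopy $f_t'$ of $F\times\C$, from $\Id$ to $\varphi^{-1}$, such that $\omega_t=f_t'^*\omega$ tames $I_t$.

\emph{Step 3: Moser's argument.} Both $\omega$ and $\omega_t$ tame $I_t$, so the segment between them consists of symplectic forms. The homotopy formula gives compactly supported $1$-forms $\alpha_t$ with $\omega_t-\omega=d\alpha_t$ and $\alpha_0=0$. Since $\omega_1=\omega$, the form $\alpha_1$ is closed, and after replacing $\alpha_t$ by $\alpha_t-t\alpha_1$ we may assume $\alpha_1=0$. Moser's argument along the segments gives compactly supported diffeomorphisms $\nu_t$ with $\nu_t^*\omega_t=\omega$ and $\nu_0=\nu_1=\Id$. Then $f_t'\circ\nu_t$ is a path in $\Symp_c(F\times\C)$ from $\Id$ to $\varphi^{-1}$.
\end{proof}

\section{The Dehn--Seidel twist and symplectic homeomorphisms}\label{sec:twist}

In this section $M$ is an arbitrary Liouville domain of dimension $2n\geq4$.

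\subsection{Reduction to exact maps}

For $\varphi\in G$, let $\Fl(\varphi)\in H^1_c(X;\R)$ be the class of $\varphi^*\lambda-\lambda$. We have
\[
\Fl(\varphi\psi)=\psi^*\Fl(\varphi)+\Fl(\psi),\qquad\Fl\bigl(\varphi^{Z^{-t}}\bigr)=e^{-t}\,\Fl(\varphi).
\]
Let $\Gex$ be the subgroup of \emph{exact} maps, those with $\Fl=0$. It contains the Dehn--Seidel twists, because $H^1_c(T^*S^n;\R)=0$.

\begin{lemma}\label{lem:exact}
If $\psi\in\Gex$ lies in the identity component of $\Gb$, then it lies in the identity component of $\overline{\Gex}$.
\end{lemma}

\begin{proof}
Small elements of $\Gb$ are properly homotopic to the identity of $X$. So the subgroup $A\subset\Gb$ of maps acting trivially on $H^1_c(X;\R)$ is open, and it contains the identity component $\Gb^{\,0}$. Consider the word of degree one
\[
E(\varphi)=\varphi^{-1}\circ\varphi^c\circ\varphi^c,\qquad c=Z^{-\log2}.
\]
For $\varphi\in A\cap G$, the formulas above give $\Fl(E(\varphi))=(-1+\frac12+\frac12)\Fl(\varphi)=0$. By continuity $E(A)\subset\overline{\Gex}$. Thus $E(\Gb^{\,0})$ is a connected subset of $\overline{\Gex}$ which contains $\Id$ and $E(\psi)$. Finally, replacing $c$ by $Z^{-t}$, $0\leq t\leq\log2$, gives a path in $\Gex$ from $\psi$ to $E(\psi)$.
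\end{proof}

\subsection{Closing up the graph}

Give $X\times X$ the Liouville form $\mathrm{pr}_1^*\lambda-\mathrm{pr}_2^*\lambda$. This form vanishes on the diagonal $\Delta$, which is invariant under the Liouville flow. Let $M^+\subset X$ be a compact neighbourhood of $M$. Choose a Liouville domain $Y_0\subset X\times X$, with completion $X\times X$, whose interior contains $M^+\times M^+$. Then $\Delta\cap Y_0$ is an exact Lagrangian copy of $M$ with Legendrian boundary.

Attach to $Y_0$, along this Legendrian, the cotangent bundle of a second copy $M''$ of $M$. Concretely, choose a handle decomposition of $M''$ relative to its boundary and attach the corresponding Weinstein handles. This closes up the diagonal to a closed connected exact Lagrangian
\[
\Lambda=(\Delta\cap Y_0)\cup M''.
\]
The cocore of a top-dimensional handle of $M''$ is a Lagrangian disc. Attach one more handle along its boundary, to complete it to a Lagrangian sphere $K$. We obtain a Liouville domain $Y\supset Y_0$, in which $K$ is disjoint from $Y_0$ and meets $\Lambda$ transversally in one point.

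For $\varphi\in\Gex$, let $\Lambda_\varphi\subset Y$ be obtained from $\Lambda$ by replacing the diagonal with the graph $\{(z,\varphi(z))\}$. It is a closed connected Lagrangian. It is exact, because $\varphi^*\lambda-\lambda$ has a primitive which vanishes outside $M$.

We work in the derived Fukaya category of closed exact Lagrangians of $Y$, ungraded and with coefficients in $\Z/2$ \cite{Se08}. We use the following facts about a closed connected exact Lagrangian $N\subset Y$.
\begin{itemize}
\item[(F1)] The ring $HF(N,N)$ is isomorphic to $H^*(N;\Z/2)$. In particular it is non-zero, each of its elements is invertible or nilpotent, and its only idempotents are $0$ and $1$.
\item[(F2)] A closed connected exact Lagrangian $N'\subset Y$ contained in a Weinstein disc neighbourhood $U$ of $N$ is isomorphic to $N$.
\end{itemize}
In $T^*N$, (F2) is the theorem of Abouzaid and Kragh \cite{Ab12,Kr13,AK18}. It transfers to $Y$ as follows. Since $N$ is exact, we can change the Liouville form of $Y$ by an exact form so that it is the canonical one on $U$. Then $U$ is a Liouville subdomain, and Floer cohomology and its products for closed exact Lagrangians in $U$ are the same in $U$ and in $Y$ \cite[Lemma 7.5]{Se08}.

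\begin{prop}\label{prop:invariance}
If $\varphi\in\Gex$ lies in the identity component of $\Gb$, then $\Lambda_\varphi$ is isomorphic to $\Lambda$.
\end{prop}

\begin{proof}
Let $U$ be a Weinstein disc neighbourhood of $\Lambda$, so thin that every $(z,z')\in U\cap Y_0$ with $z'\in M$ has $z\in M^+$. There is $\varepsilon>0$ such that $\Lambda_\theta\subset U$ for every $\theta\in\Gex$ with $\|\theta\|<\varepsilon$.

Let $\psi\in\Gex$ be arbitrary. Define $\Psi:U\to Y$ as $\Id\times\psi$ on $U\cap Y_0$ and as the identity elsewhere. It only moves points of $M^+\times M$, and it keeps them in this subset of the interior of $Y_0$. So $\Psi$ is a symplectic embedding, and $\Psi(U)$ is a Weinstein neighbourhood of $\Psi(\Lambda)=\Lambda_\psi$. For $\|\theta\|<\varepsilon$ this neighbourhood contains $\Psi(\Lambda_\theta)=\Lambda_{\psi\theta}$. By (F2), $\Lambda_{\psi\theta}$ is isomorphic to $\Lambda_\psi$.

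As $\varepsilon$ does not depend on $\psi$, we get $\Lambda_\psi\cong\Lambda$ for every $\psi$ in the subgroup $H$ generated by the exact maps of norm less than $\varepsilon$. By Lemma~\ref{lem:open}, $\overline H$ contains the identity component of $\overline{\Gex}$, and $\overline H\cap\Gex=H$. Lemma~\ref{lem:exact} then gives $\varphi\in H$.
\end{proof}

\subsection{The exact triangle for graphs}

Let $L\subset M$ be a Lagrangian sphere. Mak and Wu \cite[Theorem 1.1(1)]{MW18} prove that the graph of $\tau_L^{-1}$ is Hamiltonian isotopic to the surgery of $L\times L$ and $\Delta$ along their clean intersection. The trace of this surgery is an exact Lagrangian cobordism whose three ends are these Lagrangians. By the theorem of Biran and Cornea \cite{BC14}, the ends of such a cobordism form an exact triangle. This is the proof given in \cite{MW18} of the triangle of Wehrheim and Woodward \cite{WW16}. We need it in the following form.

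\begin{prop}\label{prop:triangle}
For every $\psi\in\Gex$ and every Lagrangian sphere $L\subset M$, there is an exact triangle in the derived Fukaya category of $Y$
\[
L\times\psi(L)\longrightarrow\Lambda_\psi\longrightarrow\Lambda_{\psi\tau_L^{-1}}\longrightarrow L\times\psi(L).
\]
\end{prop}

\begin{proof}
The surgery and the Hamiltonian isotopy take place in $U_L\times U_L$, where $U_L\subset M$ is a Weinstein neighbourhood of $L$. Outside this set, the cobordism is the product of the diagonal with a curve. Apply $\Id\times\psi$ to the part of the cobordism over $M\times M$, and extend it by the product of the rest of $\Lambda$ with the same curve. This gives an exact cobordism in $Y\times\C$ with ends $L\times\psi(L)$, $\Lambda_\psi$ and $\Lambda_{\psi\tau_L^{-1}}$, to which \cite{BC14} applies.
\end{proof}

Other conventions reverse all the arrows, or exchange $\tau_L$ and $\tau_L^{-1}$ for all $L$ at once. The argument below is insensitive to both changes.

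\subsection{Proof of Theorem~\ref{thm:A}}

Suppose that a non-empty product of right-handed twists lies in the identity component of $\Gb$. Then so does its inverse, which after relabelling is $\psi_m$, where
\[
\psi_0=\Id,\qquad\psi_j=\tau_{L_1}^{-1}\cdots\tau_{L_j}^{-1}.
\]
Write $\Lambda_j=\Lambda_{\psi_j}$. Proposition~\ref{prop:invariance} gives an isomorphism $\iota:\Lambda_m\to\Lambda$. Proposition~\ref{prop:triangle} gives morphisms $s_j:\Lambda_{j-1}\to\Lambda_j$ with cone $L_j\times\psi_{j-1}(L_j)$.

These cones lie in $Y_0$, so they are disjoint from $K$. Hence each $s_j$ induces an isomorphism $HF(K,\Lambda_{j-1})\to HF(K,\Lambda_j)$. The endomorphism
\[
e=\iota\circ s_m\circ\dots\circ s_1\in HF(\Lambda,\Lambda)
\]
therefore acts invertibly on $HF(K,\Lambda)=\Z/2$. It is not nilpotent, so it is invertible by (F1).

It follows that $s_1$ has a left inverse $r:\Lambda_1\to\Lambda$. Then $s_1\circ r$ is a non-zero idempotent of $HF(\Lambda_1,\Lambda_1)$, and by (F1) it is the identity. Thus $s_1$ is an isomorphism, and its cone $L_1\times L_1$ is a zero object. This contradicts (F1) for $L_1\times L_1$, and proves the first assertion.

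The second assertion follows by taking all the $L_j$ equal, since the identity component of $\Gb$ is a subgroup which contains both the path component of the identity and $\overline{G_0}$. \qed

\begin{thebibliography}{99}

\bibitem{Ab12} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012), 251--313.

\bibitem{AK18} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018), 207--237.

\bibitem{AMW25} M.~Atallah, C.~Y.~Mak and W.~Wu, \emph{$C^0$-rigidity of the Hamiltonian diffeomorphism group of symplectic rational surfaces}, arXiv:2508.20285 (2025).

\bibitem{BGZ19} K.~Barth, H.~Geiges and K.~Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019); arXiv:1607.03310.

\bibitem{BC14} P.~Biran and O.~Cornea, \emph{Lagrangian cobordism and Fukaya categories}, Geom. Funct. Anal. 24 (2014), 1731--1830.

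\bibitem{Ce69} A.~V.~\v Cernavski\u\i, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. 79 (1969), 307--356.

\bibitem{CE12} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{EK71} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{EP96} Y.~Eliashberg and L.~Polterovich, \emph{Local Lagrangian $2$-knots are trivial}, Ann. of Math. 144 (1996), 61--76.

\bibitem{Ev11} J.~D.~Evans, \emph{Symplectic mapping class groups of some Stein and rational surfaces}, J. Symplectic Geom. 9 (2011), 45--82.

\bibitem{Fa80} A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 45--93.

\bibitem{Gr85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

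\bibitem{Ja21} A.~Jannaud, \emph{Dehn-Seidel twist, $C^0$ symplectic topology and barcodes}, arXiv:2101.07878 (2021).

\bibitem{Ja22} A.~Jannaud, \emph{Free subgroup of the $C^0$ symplectic mapping class group}, arXiv:2211.05570 (2022).

\bibitem{Ke14} A.~Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. 7 (2014), 436--474.

\bibitem{KSW26} A.~Keating, I.~Smith and M.~Wemyss, \emph{Splitting symplectic monodromy}, arXiv:2601.20438 (2026).

\bibitem{Kr13} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. 17 (2013), 639--731.

\bibitem{LMP98} F.~Lalonde, D.~McDuff and L.~Polterovich, \emph{On the flux conjectures}, in Geometry, topology, and dynamics, CRM Proc. Lecture Notes 15, 1998, 69--85.

\bibitem{MW18} C.~Y.~Mak and W.~Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018); arXiv:1509.08028.

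\bibitem{MS12} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, AMS Colloquium Publications 52, 2012.

\bibitem{OAI26} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, github.com/openai/math (2026).

\bibitem{Se98} P.~Seidel, \emph{Symplectic automorphisms of $T^*S^2$}, arXiv:math/9803084 (1998).

\bibitem{Se00} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000), 103--149.

\bibitem{Se08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Sey13} S.~Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013), 4920--4960.

\bibitem{Sm59} S.~Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem{WW16} K.~Wehrheim and C.~Woodward, \emph{Exact triangle for fibered Dehn twists}, Res. Math. Sci. 3 (2016).

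\bibitem{We91} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.

\bibitem{Wu14} W.~Wu, \emph{Exact Lagrangians in $A_n$-surface singularities}, Math. Ann. 359 (2014), 153--168.

\end{thebibliography}

\end{document}
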